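\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\SS}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\NN}{\mathscr{N}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Convex sets with congruent planar shadows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ and $L$ be compact convex sets in $\RR^n$, $n\geq 3$, whose orthogonal
projections onto every two-dimensional subspace are congruent. It was
conjectured that $K$ must be a translate of $L$ or of $-L$, until Zhang found a
counterexample. We determine all pairs with this property, assuming neither
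smoothness nor absence of symmetries. If $K$ is not a translate of $\pm L$, then
the pair is governed by a single quadratic form $Q$. After translations, the odd
part of the support function of $K$ is, up to sign, a function of $Q$, and $L$
is obtained by reversing the sign of this odd part on one pair of antipodal caps.

It follows that sets with congruent planar shadows always have equal volume,
although they need not be congruent. They are congruent if they have constant
width, and they agree up to translation and sign if at most one shadow is
centrally symmetric. The classification also describes all pairs of equal mean
width for which each planar shadow of $K$ can be moved rigidly into the
corresponding shadow of $L$.
\end{abstract}

\maketitle

Suppose that two compact convex sets $K$ and $L$ in $\RR^n$ cast congruent
shadows (orthogonal projections) on every two-dimensional subspace. The rigid
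motion matching the shadows may change arbitrarily from one plane to the next,
and may reverse orientation. How are $K$ and $L$ related?

If all of the motions are translations, then $K$ is a translate of $L$, by a
theorem of Nakajima and S\"uss from 1932. The sets $L$ and $-L$ also have
congruent shadows, and the problem of Nakajima and S\"uss
\cite[Problem~3.2]{Gardner} asks whether anything else can happen. Nothing else
happens if the motions are orientation preserving and the shadows have no
rotational symmetries (Golubyatnikov \cite{Gol}; see also \cite{Myr}), if the
motions are rotations about the origin (Ryabogin \cite{Rya}), or if $K$ and $L$
are polytopes (Myroshnychenko and Ryabogin \cite{MR}). Zhang \cite{Zhang} then
answered the question in the negative. He attached small bumps to an ellipsoid
at the ends of its longest and shortest axes, in such a way that the shadows of
the two resulting bodies are matched by reflections in the principal axes of
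ellipses. This example leaves open which bodies are determined by their shadows,
and what two bodies with congruent shadows must have in common.

The same issue arises in covering problems. Klain \cite{Klain} showed that two
sets of equal mean width are translates, provided each planar shadow of one can
be translated into the corresponding shadow of the other. He asked what can be
said when rigid motions replace translations \cite[Question~III]{Klain}.
Alfonseca and Cordier \cite{AC} showed that covering shadows by rotations does
not in general imply covering the body. For sets of equal mean width, Klain's
question for planar shadows reduces to the problem above.

We solve the problem of congruent planar shadows in every dimension. In the
following statements, $K$ and $L$ are arbitrary compact convex sets in $\RR^n$,
where $n\geq3$.
\begin{enumerate}
\item[(1)] The following are equivalent:
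\begin{enumerate}
\item[\bf (i)] For every plane $\xi$, the shadows $K_\xi$ and $L_\xi$ are congruent.
\item[\bf (ii)] Either $K$ is a translate of $\pm L$, or $(K,L)$ belongs to an
explicit family of \emph{exceptional pairs}, each built from a quadratic form.
\end{enumerate}
(Theorem~\ref{main})\\

\item[(2)] Sets with congruent planar shadows have the same volume, and the same
intrinsic volumes of every order. (Corollary~\ref{volume})\\

\item[(3)] If $K$ has at most one centrally symmetric planar shadow, or has a
real-analytic support function, then its planar shadows, known only up to
congruence, determine $K$ up to translation and sign. If $K$ has constant
width, they determine $K$ up to congruence. (Corollary~\ref{unique})
\end{enumerate}
The exceptional family is a direct enlargement of Zhang's example, and the idea
behind it is his. The content of the theorem is that there are no other
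mechanisms: a quadratic form, absent from the hypothesis, can always be
recovered from the two sets.

The proof compares two flows on the space of orthonormal frames of $\RR^3$, one
preserving the support function of $K$ and the other that of $L$. This is an
infinitesimal relative of Ryabogin's method of composing rotations of nearby
great circles \cite{Rya}. It produces a quadratic form near a dense set of the
relevant planes (Section~\ref{local}). Singularities of the support functions
are then used to show that these forms all agree (Section~\ref{axes}). Related
work on projections that are similar, congruent in higher dimension, or
rotationally symmetric appears in \cite{GV}, \cite{ACR} and \cite{MRS},
respectively.

\section{Background}\label{background}

Let $\KK_n$ be the family of compact convex subsets of $\RR^n$. A \emph{plane}
is a two-dimensional linear subspace, and $K_\xi$ is the orthogonal projection of
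$K$ onto a subspace $\xi$. The support function $h_K$ is a Lipschitz function on
$\SS^{n-1}$, and its restriction to $\xi$ is the support function of $K_\xi$. A
function on the sphere is \emph{linear} if it is the restriction of a linear
function. A \emph{form} is a homogeneous polynomial. We identify quadratic forms
with symmetric matrices and with the associated bilinear forms. See
\cite{Gardner,Schneider} for standard facts about convex sets.

If $K_\xi$ and $L_\xi$ are congruent for every plane $\xi$, then $h_K$ and $h_L$
have the same integral over every great circle. The spherical Radon transform is
injective on even continuous functions \cite[Appendix~C]{Gardner}, so $h_K$ and
$h_L$ have the same even part $h_0$. We may therefore write
\begin{equation}\label{split}
h_K=h_0+p+q,\qquad h_L=h_0+p-q,
\end{equation}
with $p$ and $q$ odd and Lipschitz. Put $f=p+q$ and $g=p-q$. Translations of $K$
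and $L$ change $p$ and $q$ by arbitrary linear functions, and replacing $L$ by
$-L$ interchanges $p$ and $q$. Thus $K$ is a translate of $\pm L$ precisely when
$p$ or $q$ is linear.

Call an orthogonal map $\sigma$ of $\xi$ a \emph{congruence} if
$h_K-h_L\circ\sigma$ is linear on $\xi$. Equivalently, $h_0\circ\sigma=h_0$ and
$f-g\circ\sigma$ is linear on $\xi$. If $\sigma$ is a reflection, the second
condition says that
\begin{equation}\label{refl}
p-p\circ\sigma\quad\hbox{and}\quad q+q\circ\sigma\quad\hbox{are linear on }\xi .
\end{equation}
Let $\Lambda$ be the open set of planes on which neither $p$ nor $q$ is linear.
On such a plane neither $f$ nor $g$ is linear, and $\pm I$ are not congruences.

The next two lemmas are versions of classical facts about separately polynomial
and separately rational functions.

\begin{lemma}\label{poly}
Let $\NN$ be a nonempty open set of planes in $\RR^n$. Let $\Phi$ be a function
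on their union that restricts to a form of degree $k$ on each of them. Then
$\Phi$ agrees with a single form of degree $k$ on all planes of some nonempty
open subset of $\NN$.
\end{lemma}

\begin{proof}
Pass to an affine chart, in which planes become lines. Take a line of $\NN$, and
$n-1$ independent directions close to its direction. On a small parallelotope
with these edge directions, centered on the line, $\Phi$ is a polynomial of
degree at most $k$ in each variable separately. By Lagrange interpolation it is
a polynomial there. Its total degree is at most $k$, because this is so along an
open set of lines. Its homogenization agrees with $\Phi$ on every plane of $\NN$
that meets the interior of the parallelotope.
\end{proof}

In $\RR^3$ we describe a plane by a unit normal $w$, and write
$C_w=w^\perp\cap\SS^2$. The \emph{band} of an open set $O\subseteq\SS^2$ is the
open set $B(O)=\bigcup_{w\in O}C_w$. If $O$ is nonempty, then every great circle
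meets $B(O)$ in a set containing an arc.

\begin{lemma}\label{rational}
Let $O\subseteq\SS^2$ be nonempty and open, and let $\Phi$ be a measurable
function on $\RR^3$, homogeneous of integer degree. Suppose that, for almost
every $w\in O$, the function $\Phi$ agrees almost everywhere on $w^\perp$ with a
quotient of forms of degree at most $d$. Then one rational function $\Phi_0$
agrees with $\Phi$ almost everywhere on $w^\perp$, for almost every $w\in O$.

For almost every $w$, the reduced denominator of $\Phi_0$ restricts to that of
$\Phi_0|_{w^\perp}$. In particular, $\Phi_0$ is a form if its restrictions are.
The same holds for vector-valued $\Phi$ and least common denominators.
\end{lemma}

\begin{proof}
Choose generic points on two different circles of $O$, and an affine chart that
sends them to infinity along the coordinate axes. In a small rectangle,
$\Phi(x,y)$ is then rational on almost every horizontal and almost every
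vertical line. Let $r_y$ be the rational function representing $\Phi(\cdot,y)$.
By Fubini's theorem there are distinct $x_1,\dots,x_{2d+1}$ such that each
$\Phi(x_i,\cdot)$ is rational almost everywhere, and $\Phi(x_i,y)=r_y(x_i)$ for
almost every $y$.

The $2d+1$ linear equations $b(x_i,y)\Phi(x_i,y)=a(x_i,y)$ have a nonzero
solution in polynomials $a,b$ of degree at most $d$ in $x$, with coefficients in
$\RR(y)$. For almost every $y$, the numerator of $br_y-a$ has degree at most $2d$
and has $2d+1$ zeros. So $b\neq0$, and $\Phi=a/b$ almost everywhere in the
rectangle. The equality extends along almost every plane of $O$ that meets the
rectangle. These planes fill a band, which every other plane meets in an arc, so
it extends along almost every plane of $O$.

Finally, ternary forms without a common factor have finitely many common zeros
in the complex projective plane, and almost every real line avoids them.
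\end{proof}

\begin{lemma}\label{empty}
If $\Lambda=\emptyset$, then $p$ or $q$ is linear.
\end{lemma}

\begin{proof}
Extend $p$ and $q$ homogeneously with degree one. A function linear on every
plane is additive, hence linear.

Let $n=3$, and suppose that neither function is linear. Then $p$ is linear on
the nonempty open set of planes where $q$ is not. By Lemma~\ref{poly}, after
subtracting a linear function, $p$ vanishes on a band. It then vanishes on every
plane on which it is linear. Normalize $q$ in the same way. A plane containing a
point where $p\neq0$ and a point where $q\neq0$ belongs to $\Lambda$, a
contradiction.

Let $n>3$, and suppose that $p$ is nonlinear on a plane $\xi$. By the first
case, $q$ is linear on every three-dimensional subspace containing $\xi$. So
$q(x+a)=q(x)+q(a)$ for all $x\in\RR^n$ and $a\in\xi$. This also holds for planes
near $\xi$. The vectors $a$ with this property form a group containing an open
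set, so $q$ is additive.
\end{proof}

We will use moving frames on a disc $O\subseteq\SS^2$. Let $e_1,e_2$ be a smooth
orthonormal tangent frame with $e_1\times e_2=w$, and write
$$dw=\eta_1e_1+\eta_2e_2,\qquad de_1=\omega e_2-\eta_1w,\qquad
de_2=-\omega e_1-\eta_2w .$$
Let $\partial_i$ be differentiation along $e_i$, and let $\omega_i=\omega(e_i)$.
The structure equations of the sphere are
\begin{equation}\label{structure}
d\eta_i=\omega_i\,\eta_1\wedge\eta_2,\qquad
\partial_1\omega_2-\partial_2\omega_1+\omega_1^2+\omega_2^2=-1 .
\end{equation}
We abbreviate $c=\cos\theta$ and $s=\sin\theta$. The positively oriented
orthonormal frames $(u,v,w)$ with $w\in O$ are parametrized by
$u=ce_1+se_2$ and $v=-se_1+ce_2$.

\section{Different sets with congruent shadows}

Let $Q(u)=\sum_i\lambda_iu_i^2$ in some orthonormal coordinates, where
$$\lambda_1>\lambda_2\geq\cdots\geq\lambda_{n-1}>\lambda_n .$$
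On the sphere, $\{Q>\lambda_2\}$ consists of two antipodal caps, distinguished by
the sign of $u_1$. Likewise $\{Q<\lambda_{n-1}\}$ consists of two caps,
distinguished by the sign of $u_n$. Call $(K,L)$ an \emph{exceptional pair} if,
for some such $Q$ and after translating $K$ and $L$, the identities
\eqref{split} hold with functions of the following kind.
\begin{enumerate}
\item[\bf (a)] Neither $p$ nor $q$ is identically zero, and
$$p(u)=\sgn(u_1)\,F(Q(u)),\qquad q(u)=\sgn(u_n)\,G(Q(u)),$$
where $F$ and $G$ are continuous, $F(t)=0$ for $t\leq\lambda_2$, and $G(t)=0$ for
$t\geq\lambda_{n-1}$.
\item[\bf (b)] The function $h_0$ is even. On each great circle on which neither
$p$ nor $q$ vanishes identically, $h_0(u)$ depends only on $Q(u)$.
\end{enumerate}
Here $p$ and $q$ vanish on open sets, so they are not linear, and $K$ is not a
translate of $\pm L$.

\begin{theorem}[Congruent Shadow Theorem]\label{main}
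Let $K,L\in\KK_n$, where $n\geq3$. The following are equivalent:
\begin{enumerate}
\item[\bf (i)] For every plane $\xi$, the shadows $K_\xi$ and $L_\xi$ are congruent.
\item[\bf (ii)] Either $K$ is a translate of $L$ or of $-L$, or $(K,L)$ is an
exceptional pair.
\end{enumerate}
\end{theorem}

The implication {\bf (ii)} $\Rightarrow$ {\bf (i)} is Zhang's argument
\cite{Zhang}. Consider an exceptional pair and a plane $\xi$. If $q$ or $p$
vanishes on $\xi$, then $I$ or $-I$ is a congruence. Otherwise $Q|_\xi$ has
distinct eigenvalues. Call the eigenline of the larger eigenvalue the
\emph{upper axis}, and the other the \emph{lower axis}. On the unit circle of
$\xi$, the set $\{Q>\lambda_2\}$ consists of two arcs centered on the upper axis,
and $\{Q<\lambda_{n-1}\}$ of two arcs centered on the lower axis. Reflection in
the upper axis therefore preserves $h_0$ and $p$ and changes the sign of $q$. It
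is a congruence.

Zhang's two bodies are mirror images of each other, but this is not forced. Take
$F$ and $G$ smooth, with $p$ and $q$ supported very near the first and last
coordinate axes. Great circles meeting both supports miss a neighborhood of the
second axis. Let $h_0-1$ be a smooth even function supported in that
neighborhood, with no orthogonal symmetries other than $\pm I$. If $p$, $q$ and
$h_0-1$ are small in $C^2$, then \eqref{split} defines an exceptional pair of
smooth convex bodies. The linear part of a rigid motion taking $L$ to $K$ would
preserve $h_0$, and so would be $\pm I$. Hence $K$ and $L$ are \emph{not
congruent}.

The next three sections prove {\bf (i)} $\Rightarrow$ {\bf (ii)}. By
Lemma~\ref{empty}, we assume throughout them that {\bf (i)} holds and that
$\Lambda\neq\emptyset$.

\section{Congruences of nearby shadows}\label{local}

In this section and the next, $n=3$.

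\begin{proposition}\label{good}
Every nonempty open subset of $\Lambda$ contains a disc $O$ for which there is a
quadratic form $Q$ with the following property. For each $w\in O$, the
restriction of $Q$ to $w^\perp$ has distinct eigenvalues, and reflection in one
of its principal axes, depending continuously on $w$, is a congruence.
\end{proposition}

We call $(O,Q)$ a \emph{good disc}. In the proof we start with a small disc
$O\subseteq\Lambda$ and shrink it freely.

The Fourier coefficients $f_m(w)$ and $g_m(w)$ of $f$ and $g$ on $C_w$ are
Lipschitz in $w$. Since $f$ is odd and nonlinear on $C_w$, we may assume that
$f_m\neq0$ on $O$ for some $m\geq3$. If the rotation $\theta\mapsto\theta+\varphi$
is a congruence, then $f_m=e^{im\varphi}g_m$. If the reflection
$\theta\mapsto2\psi-\theta$ is a congruence, then
$f_m=e^{-2im\psi}\overline{g_m}$. So every congruence is a value of one of $2m$
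Lipschitz fields of orthogonal maps. The sets on which these fields are
congruences are closed and cover $O$, so one of them has an interior point. We
may therefore assume that a Lipschitz field $\sigma_w$, consisting entirely of
rotations or entirely of reflections, is a congruence for all $w\in O$.

On frames $(u,v,w)$, consider the three infinitesimal rotations given by
$$Xu=v,\ \ Xv=-u;\qquad Vv=w,\ \ Vw=-v;\qquad Hu=w,\ \ Hw=-u,$$
each of which fixes the remaining vector. In coordinates, $X=\partial_\theta$ and
\begin{equation}\label{V}
V=s\,\partial_1-c\,\partial_2+(c\,\omega_2-s\,\omega_1)\,\partial_\theta .
\end{equation}
Expanding such operators in Fourier series along the circles is a standard
device; see \cite{GK}. Say that a function of the frame has \emph{degree $k$} if
on each $C_w$ it is the restriction of a form of degree $k$ in $u$. By \eqref{V},
applying $V$ raises the degree by one.

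Put $A=\nabla f(u)\cdot v$ and $N=\nabla f(u)\cdot w$, so that
$A=X(f(u))$ and $N=H(f(u))$. Since $V$ annihilates functions of $u$, we have
\begin{equation}\label{AN}
VA=N,\qquad VN=-A
\end{equation}
in the sense of distributions.

Write $u'=\sigma_wu=(\cos\varphi)u+(\sin\varphi)v$, and put $v'=w\times u'$ and
$\varepsilon=\det\sigma_w$. For rotations, $\varphi$ depends only on $w$, and
$\sin\varphi\neq0$. For reflections, $\varphi=2(\psi-\theta)$. In both cases
$$V\varphi=-\chi(v),\qquad H\varphi=-\chi(u),\qquad Xu'=\varepsilon v',$$
where $\chi$ is the bounded $1$-form $d\varphi$ or $2(d\psi+\omega)$,
respectively. Set
$$S=\sin\varphi,\qquad \mu=\varepsilon\chi(v'),\qquad
V'=(\cos\varphi)V-SH+\mu X .$$
The field $(\cos\varphi)V-SH$ moves $w$ with velocity $-v'$, and moves $u'$ with
velocity $-\chi(v')v'$. Hence $V'u'=0$.

The function $\ell=f(u)-g(u')$ is Lipschitz and has degree $1$. Applying $V'$
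gives, almost everywhere,
\begin{equation}\label{first}
SN=\mu A-\gamma,\qquad\hbox{where }\gamma=V'\ell .
\end{equation}
Here $\mu$ has degree $1$ and $\gamma$ has degree $2$, with bounded coefficients.
The function $S$ has degree $2$, with Lipschitz coefficients. Moreover
$VS-\mu=S\nu$, where
$$\nu=2(\cot\varphi)V\varphi-H\varphi\ \ \hbox{(rotations)},\qquad
\nu=H\varphi\ \ \hbox{(reflections)}.$$
In each case $\nu$ has degree $1$, with bounded coefficients.

Now apply $V$ to \eqref{first}. By \eqref{AN} we obtain
$S\nu N=(S+V\mu)A-V\gamma$. Eliminating $SN$ by \eqref{first} yields the basic
identity
\begin{equation}\label{basic}
RA=V\gamma-\nu\gamma,\qquad\hbox{where } R=S+V\mu-\nu\mu .
\end{equation}
This is to be read one Fourier coefficient at a time, in $H^{-1}_{\rm loc}(O)$,
which is a module over the Lipschitz functions. The differentiation is
legitimate, because the coefficients $A_m=imf_m$ and those of $S$ are Lipschitz.
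Thus each coefficient of $SN$ or $\mu A$ is a finite sum of products of a
Lipschitz function and a bounded function, and the Leibniz rule holds for these.

Proposition~\ref{good} follows from the next three lemmas.

\begin{lemma}\label{dichotomy}
After shrinking $O$, one of the following holds:
\begin{enumerate}
\item[\bf (A)] $R=0$.
\item[\bf (B)] For every $w\in O$ there are real forms $R_w\neq0$ and $P_w$ on
$w^\perp$, of degrees $2$ and $3$, such that $R_wA=P_w$ on $C_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{basic}, $R$ has degree $2$ and the right side has degree $3$. So the
Fourier coefficients of $R$ satisfy
$$R_2A_{m-2}+R_0A_m+R_{-2}A_{m+2}=0\qquad(m\hbox{ odd},\ |m|\geq5).$$
Suppose that the vectors $(A_{m-2},A_m,A_{m+2})$ span $\CC^3$ at some point.
Near that point, three of them form a matrix with a Lipschitz inverse, and
{\bf (A)} follows. Otherwise, at each $w$ some nonzero complex function of degree
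$2$ multiplies $A$ into a function of degree $3$. Its real or imaginary part
gives {\bf (B)}.
\end{proof}

\begin{lemma}\label{flat}
In case {\bf (A)}, the disc $O$ contains a good disc.
\end{lemma}

\begin{proof}
We first show that $\sigma_w$ is smooth. Write $\mu=Z\cdot v$ for a bounded
tangent field $Z$ on $O$. Then $V\mu=-(\nabla_vZ)\cdot v$, so the equation
$V\mu=\nu\mu-S$ prescribes the symmetric part of $\nabla Z$. Its trace-free part
is a Cauchy--Riemann operator applied to $Z$. The right side of the equation is
a smooth function of the frame, of $Z$, and of the angle ($\varphi$ for
rotations, $\psi$ for reflections). Since $Z\cdot v=\varepsilon\chi(v')$, the
gradient of this angle is a smooth function of $w$, $Z$ and the angle itself.
Elliptic regularity gives $Z\in W^{1,r}_{\rm loc}$ for all finite $r$. Iterating
shows that $Z$ and the angle are smooth.

Suppose that the $\sigma_w$ are rotations. Put $t=\cot\varphi$ and
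$\beta=\mu/S=(tVt-Ht)/(1+t^2)$. Then $R/S=1+V\beta+\beta^2$. Since
$V^2t=\nabla^2t(v,v)$ and $VHt=\nabla^2t(u,v)$, the equation $R=0$ becomes
\begin{equation}\label{cot}
t\,\nabla^2t(v,v)-\nabla^2t(u,v)+1+t^2+\frac{|\nabla t|^2}{1+t^2}=0 .
\end{equation}
The first two terms equal $(t+\frac12\partial_\theta)\nabla^2t(v,v)$, and the
others do not depend on $\theta$. As $t\pm i\neq0$, the trace-free part of
$\nabla^2t$ vanishes. So $\nabla^2t$ is a function $\rho$ times the metric. On
the unit sphere the Ricci identity gives $d\rho=-dt$, so $\rho=k-t$ for a
constant $k$. Also $d|\nabla t|^2=2\rho\,dt$. Comparing with \eqref{cot}, we find
$$|\nabla t|^2=2kt-t^2+k'=-(1+kt)(1+t^2)$$
for a constant $k'$. If $t$ is nonconstant, the second equality is a polynomial
identity in $t$. It forces $k=0$, and then $|\nabla t|^2<0$. If $t$ is constant,
then \eqref{cot} reads $1+t^2=0$. Both are impossible.

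So the $\sigma_w$ are reflections. Choose the frame so that $e_1$ spans the axis
of $\sigma_w$. Then
$$S=-2sc,\qquad \mu=-2(s\omega_1+c\omega_2),\qquad \nu=-2(c\omega_1+s\omega_2).$$
By \eqref{V},
\begin{align*}
R={}&2c^2(\partial_2\omega_2-3\omega_1\omega_2)
-2s^2(\partial_1\omega_1+3\omega_1\omega_2)\\
&-2sc\,(1+\partial_1\omega_2-\partial_2\omega_1+\omega_1^2+\omega_2^2).
\end{align*}
The last term vanishes by \eqref{structure}. Hence
\begin{equation}\label{liouville}
\partial_2\omega_2=3\omega_1\omega_2=-\partial_1\omega_1 .
\end{equation}
These are the classical equations of a Liouville net, and we integrate them as
follows. By \eqref{structure} and \eqref{liouville}, the $1$-form
$\omega_2\eta_1-\omega_1\eta_2$ is closed. So there is a function $\delta>0$ with
$d\delta=2\delta(\omega_2\eta_1-\omega_1\eta_2)$. Next,
$$d(\delta\omega_2\eta_1)=\delta(3\omega_1\omega_2-\partial_2\omega_2)\,
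\eta_1\wedge\eta_2=0 .$$
Choose $a$ with $da=2\delta\omega_2\eta_1$, and put $b=a-\delta$, so that
$db=2\delta\omega_1\eta_2$. Then \eqref{V} gives $V(ac^2+bs^2)=0$.

If $O$ is a small round disc, the frames with a given $u$ form a single integral
curve of $V$. So $ac^2+bs^2$ is a function of $u$ alone. It is a quadratic form
on each circle $C_w$. By Lemma~\ref{poly}, after shrinking $O$, it comes from one
quadratic form $Q$. The restriction of $Q$ to $w^\perp$ has eigenvalues $a>b$,
and $e_1$ is a principal axis.
\end{proof}

\begin{lemma}\label{poles}
In case {\bf (B)}, the disc $O$ contains a good disc.
\end{lemma}

\begin{proof}
Suppose first that $f$ has degree $3$ on all circles of some disc. Then so does
$g$. By Lemma~\ref{poly}, on a smaller disc they are restrictions of real cubic
forms $\hat f$ and $\hat g$. Their Fourier coefficients of index $-3$ are
$\hat f(z)/8$ and $\hat g(z)/8$, where $z=e_1+ie_2$. These have equal modulus,
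and are nonzero because $f$ and $g$ are not linear on $C_w$. Thus the holomorphic
function $\hat f/\hat g$ has modulus one on an open subset of the irreducible
cone $\{z\in\CC^3: z\cdot z=0\}$. It follows that $\hat f=k\hat g$ on the cone,
with $|k|=1$. Complex conjugation shows that $k=\pm1$. Then $\hat f-k\hat g$ is
divisible by $z\cdot z$, so $p$ or $q$ is linear on $C_w$. This contradicts
$O\subseteq\Lambda$.

We may therefore assume that $f$ has degree $3$ on no circle of $O$. Then $R_w$
does not divide $P_w$ and is not a multiple of $|u|^2$. Since $A$ is bounded, any
real linear factor of $R_w$ could be cancelled against $P_w$. Hence $R_w$ is
definite.

Extend $\nabla f=Av+Nw$ to a vector field $\Phi$ on $\RR^3$, homogeneous of
degree $2$. For almost every $w$, equation \eqref{first} gives
$$R_wAv=P_w(u)\,(w\times u),\qquad R_wN=(\mu P_w-\gamma R_w)/S$$
on $C_w$. For rotations, $S$ is constant on $C_w$. For reflections, $S$ is a
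product of two real linear forms, which divide the numerator because $N$ is
bounded. In either case $\Phi$ is rational on $w^\perp$, with least common
denominator $R_w$. By Lemma~\ref{rational}, there is a quadratic form $D$ on
$\RR^3$ whose restriction to $w^\perp$ is proportional to $R_w$ for almost every
$w\in O$.

The function $\partial_\theta(g\circ\sigma_w)=A-\partial_\theta\ell$ has the same
denominator $R_w$. Repeating the argument with $g$ and $\sigma_w^{-1}$, we obtain
a quadratic form $D'$ such that $D'\circ\sigma_w$ is proportional to $D$ on
$w^\perp$. After shrinking $O$, this holds for all $w\in O$, both restrictions
are definite, and they have distinct eigenvalues.

The restriction of $D$ to $w^\perp$ has trace $\tau(w)=(\tr D)|w|^2-D(w)$ and
determinant $(\adj D)(w)$. Define $\tau'$ similarly from $D'$. Proportionality
gives the polynomial identity
$$\tau^2\,\adj D'=\tau'^{\,2}\,\adj D ,$$
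in which no factor is zero. The forms $\tau$ and $\tau'$ are not coprime, since
$\tau^2$ cannot divide the quadratic form $\adj D$. Suppose that they are not
proportional. Then $\tau=l_0l$ and $\tau'=l_0l'$ for real linear forms, with
$l,l'$ independent. Hence $\adj D$ is a multiple of $l^2$, and a positive
multiple, because $D$ is definite on $w^\perp$. So $D$ has rank two, with nonzero
eigenvalues of the same sign. But then $\tau$ is definite, contradicting
$\tau=l_0l$.

Thus $\tau$ and $\tau'$ are proportional, and so are $D$ and $D'$. It follows
that $\sigma_w$ preserves the restriction of $D$ to $w^\perp$. Since
$\sigma_w\neq\pm I$, it is the reflection in a principal axis. Take $Q=D$.
\end{proof}

\section{Shadows with an axis of symmetry}\label{axes}

Good discs are dense in $\Lambda$, but different discs could carry unrelated
quadratic forms. We now rule this out.

All quadratic forms $Q$ in this section are nonconstant on $\SS^2$. Call $Q$ and
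$\alpha Q+\beta|u|^2$ \emph{equivalent}, for $\alpha\neq0$. Equivalent forms have
the same principal axes on every plane. The vector field
$$T_Q=u\times Qu$$
is tangent to the level curves of $Q$ on $\SS^2$. Call $Q$ \emph{zonal} if it has
a double eigenvalue. It is then equivalent to $z^2$, where $z$ is the height
along some axis. For $Q=z^2$ we have $T_Q=-zJ$, where $J$ is the infinitesimal
rotation about that axis.

Call $w$ \emph{umbilic} if $Q|_{w^\perp}$ has a double eigenvalue; there are
finitely many such $w$. A function $p$ is \emph{symmetric} about a line in
$w^\perp$ if $p-p\circ\sigma$ is linear on $C_w$, where $\sigma$ is reflection in
that line. Let $Z_Q(p)$ be the set of non-umbilic $w$ for which $p$ is symmetric
about a principal axis of $Q|_{w^\perp}$. It is closed in the set of non-umbilic
directions. By \eqref{refl} and oddness, on a good disc $p$ is symmetric about
one principal axis, and $q$ about the other.

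A \emph{singular arc} of $p$ is a smooth regular arc, at no point of which $p$ is
real-analytic as a function on $\SS^2$. In the next three lemmas, $p$ is any odd
Lipschitz function.

\begin{lemma}\label{quadratic}
If $Z_Q(p)$ contains a nonempty open set $O$, then $T_Qp$ agrees almost
everywhere on $B(O)$ with a quadratic form $\Gamma$.
\end{lemma}

\begin{proof}
Locally, let $e_1,e_2$ be principal axes, with eigenvalues $a,b$. Put
$$\delta=a-b,\qquad x=Q(e_1,w),\qquad y=Q(e_2,w).$$
Differentiating $Q(e_1,e_2)=0$, $Q(e_1)=a$ gives
\begin{equation}\label{xy}
\omega_1=-y/\delta,\qquad \omega_2=-x/\delta,\qquad da=-2x\,\eta_1 .
\end{equation}
Let $u'=ce_1-se_2$ and $\kappa=p(e_2)$. Symmetry about $e_1$ means that
$p(u)-p(u')=2\kappa s$. The vector field
$s\partial_1+c\partial_2+(s\omega_1+c\omega_2)\partial_\theta$ annihilates $u'$.
It moves $u$ with velocity
$$2(s\omega_1+c\omega_2)v-2sc\,w
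=-\tfrac2\delta\bigl((xc+ys)v+\delta sc\,w\bigr)=\tfrac2\delta\,T_Q .$$
The derivative of a Lipschitz function vanishes almost everywhere on its zero
set. So, for almost every $w$ at which $p$ is symmetric about $e_1$, we have
\begin{equation}\label{Tp}
T_Qp=-x\kappa\,c^2+(\delta\,\partial_2\kappa-y\kappa)\,cs
+(\delta\,\partial_1\kappa)\,s^2
\end{equation}
almost everywhere on $C_w$. The axis $e_2$ is treated in the same way. Now apply
Lemma~\ref{rational}.
\end{proof}

If $Q=z^2$, then $\Gamma=-zJp$ with $Jp$ bounded. Since every band contains an
arc of the equator, $z$ divides $\Gamma$. Thus in the zonal case $Jp$ is linear
on $B(O)$, and we can write
\begin{equation}\label{zonal}
Jp=J\ell+kz\qquad\hbox{on }B(O),
\end{equation}
for a linear function $\ell$ and a constant $k$.

\begin{lemma}\label{singular}
Let $O$ be a disc of non-umbilic directions, and let $e_1$ be a continuous field
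of principal axes of $Q$. Suppose that on every $C_w$, $w\in O$, the function $p$
is nonlinear and symmetric about $e_1$.
\begin{enumerate}
\item[\bf (i)] If $Q$ is not zonal, then $\Gamma=T_Q\ell$ for a linear function
$\ell$, and $p$ has a singular arc in $B(O)$.
\item[\bf (ii)] If $Q=z^2$ and $e_1$ is horizontal, then $p$ has a singular arc
in $B(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf (i)} Shrink $O$ so that its circles contain no eigenvector of $Q$. Then
$x,y\neq0$ on $O$, and $T_Q\neq0$ on $B(O)$. Let $\Gamma_{ij}$ be the entries of
$\Gamma$ in the basis $e_1,e_2,w$, and put $r=Q(w)$. By \eqref{Tp},
$\Gamma_{11}=-x\kappa$ and $\Gamma_{22}=\delta\,\partial_1\kappa$. In particular
$\kappa$ is smooth. Differentiate the first equation along $e_1$, using
$$\partial_1\Gamma_{11}=2\omega_1\Gamma_{12}-2\Gamma_{13},\qquad
\partial_1x=\omega_1y+a-r .$$
After eliminating $\kappa$ and $\partial_1\kappa$, and using \eqref{xy}, we get
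$$\bigl(\delta(a-r)-y^2\bigr)\Gamma_{11}-x^2\Gamma_{22}
+2xy\,\Gamma_{12}+2x\delta\,\Gamma_{13}=0 .$$
The left side is $\tr\bigl(\Gamma\adj(Q-aI)\bigr)$. In an eigenbasis of $Q$, the
equation therefore reads
$$\sum_{i=1}^3\Gamma_{ii}\prod_{j\neq i}(\lambda_j-a)=0 .$$
By \eqref{xy}, $a$ ranges over an interval. The eigenvalues $\lambda_j$ are
distinct, so all three diagonal entries of $\Gamma$ vanish in this basis. The
forms $T_Qu_i=\pm(\lambda_j-\lambda_k)u_ju_k$ span the off-diagonal forms. Hence
$\Gamma=T_Q\ell$ for a linear $\ell$.

Subtract $\ell$ from $p$, so that $\Gamma=0$. Then \eqref{Tp} gives $p(e_2)=0$.
The map $w\mapsto e_2(w)$ has Jacobian $\pm\omega_1\neq0$, so $p$ vanishes on an
open subset of the connected set $B(O)$. As $p$ does not vanish on all of $B(O)$,
it fails to be analytic at some point there. Since $p$ is invariant under the
flow of $T_Q$, an arc of the orbit through this point is singular.

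{\bf (ii)} Shrink $O$ so that its circles avoid the poles. By \eqref{zonal} we
may assume that $Jp=kz$. The flow of $J$ then changes $p$ by an analytic
function, so it suffices to find one point of $B(O)$ where $p$ is not analytic.

Suppose there is none. Let $\zeta$ denote longitude. Near the highest point of a
circle $C_w$ we have $p=kz\zeta+P(z)$, for some function $P$. Let $\zeta_0$ be
the longitude of that point. Since $p$ is odd and symmetric about $e_1$, the sum
of its values at the two points of $C_w$ of height $z$ is a constant multiple of
$z$. This sum equals $2kz\zeta_0+2P(z)$ for $z$ in an interval. So
$p=z(k\zeta+k')$ on an open set. Continue this identity analytically once around
$C_w$. The longitude changes by $2\pi$, so $k=0$, and $p$ is linear on $C_w$.
This is a contradiction.
\end{proof}

\begin{lemma}\label{two}
Let $Q$ and $Q'$ be inequivalent. If $T_Qp$ and $T_{Q'}p$ agree almost everywhere
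with quadratic forms on an open set $U$, then $p$ has no singular arc in $U$.
\end{lemma}

\begin{proof}
We have $T_Q\times T_{Q'}=\det(u,Qu,Q'u)\,u$. If this vanished identically, then
$Q'$ would be constant along the level curves of $Q$. A nondegenerate real cone
$Q=k|u|^2$ would then lie in a cone $Q'=k'|u|^2$, making the forms equivalent.
So the two fields are independent almost everywhere, and $\nabla p$ agrees almost
everywhere on $U$ with a rational vector field.

In stereographic coordinates, write a component of this field in lowest terms.
It is bounded, so each zero of its denominator in $U$ is also a zero of its
numerator. There are finitely many such points, and $p$ is analytic elsewhere.
\end{proof}

\begin{proof}[{\bf\em Proof of Theorem~\ref{main} for $n=3$}]
By Lemma~\ref{singular}, the band of any good disc $(O,Q)$ contains a singular
arc of $p$ or of $q$. If $Q$ is not zonal, it contains singular arcs of both.
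Steps~1--3 are symmetric in $p$ and $q$. We say that $T_Qp$ is \emph{globally
quadratic} if it agrees with a quadratic form almost everywhere on $\SS^2$.

\medskip\noindent{\em Step 1. If $(O,Q)$ is good and $q$ has a singular arc
$\Sigma\subseteq B(O)$, then $T_Qp$ is globally quadratic.}

Let $U$ be the open set of non-umbilic $w$ for which $C_w$ crosses $\Sigma$
transversally. Its band has full measure. By Lemma~\ref{quadratic} and the
closedness of $Z_Q(p)$, it suffices to show that $Z_Q(p)$ meets every nonempty
open set $U'\subseteq U$.

If $q$ were linear on all circles of $U'$, then by Lemma~\ref{poly} it would be
linear on a band meeting $\Sigma$, which is impossible. So we may shrink $U'$
until $q$ is nonlinear on all of its circles. If $p$ is linear on one of them, we
are done. Otherwise $U'\subseteq\Lambda$, and $U'$ contains a good disc
$(O',Q')$. The open set $B(O)\cap B(O')$ contains a subarc of $\Sigma$. By
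Lemmas~\ref{quadratic} and~\ref{two}, applied to $q$, the forms $Q$ and $Q'$ are
equivalent. Hence $O'\subseteq Z_Q(p)$.

\medskip\noindent{\em Step 2. All good discs carry equivalent forms.}

Suppose that $(O,Q)$ and $(O',Q')$ are good, with $Q$ and $Q'$ inequivalent. We
may assume that $q$ has a singular arc in $B(O)$, so that $T_Qp$ is globally
quadratic. By Lemma~\ref{two}, $p$ has no singular arc in $B(O')$. So $Q'$ is
zonal, and $q$ has a singular arc in $B(O')$. By Step~1, $T_{Q'}p$ is globally
quadratic as well. Then $p$ has no singular arc at all, so $Q$ is also zonal.

As in \eqref{zonal}, $Jp$ and $J'p$ are now linear on $\SS^2$, where $J$ and $J'$
are rotations about different axes. Hence the distribution $[J,J']p$ is linear
too. These three fields span all infinitesimal rotations, so the spherical
Laplacian $\Delta p$ is linear. Then $p+\frac12\Delta p$ is harmonic and odd,
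hence zero. So $p$ is linear, contradicting $\Lambda\neq\emptyset$.

From now on, $Q$ denotes the common form.

\medskip\noindent{\em Step 3. Both $T_Qp$ and $T_Qq$ are globally quadratic.}

Let $U$ be the open set of non-umbilic $w$ for which $q$ is nonlinear on $C_w$.
The good discs, together with the points at which $p$ is linear on $C_w$, are
dense in $U$. Hence $U\subseteq Z_Q(p)$.

If $u\notin B(U)$, then $q$ is linear on every plane through $u$. Its homogeneous
extension then satisfies $q(x+tu)=q(x)+tq(u)$ for all $x$ and $t$. Two
independent vectors $u$ with this property would make $q$ linear. So $B(U)$ omits
at most two points, and Lemma~\ref{quadratic} applies.

\medskip\noindent{\em Step 4. The form $Q$ is not zonal, and after translations
$T_Qp=T_Qq=0$.}

Suppose that $Q=z^2$. Then \eqref{zonal} holds on all of $\SS^2$, and integration
around the parallels gives $k=0$. So, up to linear functions, $p$ and $q$ depend
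only on $z$. They are therefore symmetric about the non-horizontal principal axis
on each circle of a good disc. One of them is also symmetric about the horizontal
axis. The product of the two reflections is $-I$, so that function is linear on
the circle, a contradiction.

Thus $Q$ has eigenvalues $\lambda_1>\lambda_2>\lambda_3$. By Step~3 and
Lemma~\ref{singular}{\bf (i)}, we can subtract linear functions from $p$ and $q$
to obtain $T_Qp=T_Qq=0$ almost everywhere.

\medskip\noindent{\em Step 5. The pair is exceptional.}

The Lipschitz functions $p$ and $q$ are constant on every integral curve of
$T_Q$. The level set $\{Q=\lambda_2\}$ consists of four arcs, each joining the
two middle unit eigenvectors. These points are antipodal, so $p$ and $q$ vanish
on this level set. Every other nonempty level set has two antipodal components.
Therefore $p=p_++p_-$, where $p_+$ has the form $\sgn(u_1)F(Q)$ and vanishes for
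$Q\leq\lambda_2$, while $p_-$ has the form $\sgn(u_3)G(Q)$ and vanishes for
$Q\geq\lambda_2$. Similarly $q=q_++q_-$.

Suppose that $p_+$ and $q_+$ are both nonzero. Consider the circles that meet
$\{p_+\neq0\}$ and $\{q_+\neq0\}$ and avoid the middle eigenvectors. They form a
nonempty open set. Each meets $\{Q=\lambda_2\}$ in two independent directions, so
each belongs to $\Lambda$. Hence one of them comes from a good disc. On this
circle one of the two functions, say $q$, is symmetric about the lower axis. If
$\sigma$ is reflection in that axis, then $q-q\circ\sigma=2q_+$. So $q_+$ is
linear on the circle. It also vanishes on the arcs where $Q<\lambda_2$, hence on
the whole circle, a contradiction.

In the same way, $p_-$ and $q_-$ are not both nonzero. Replacing $Q$ by $-Q$ if
necessary, we conclude that $p=p_+$ and $q=q_-$. This is condition {\bf (a)}.

The circles on which neither $p$ nor $q$ vanishes identically form an open subset
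of $\Lambda$ containing no umbilics. On a good disc in this set, the congruence
must be reflection in the upper axis, by \eqref{refl}. So $h_0$ is invariant
under that reflection. By density and continuity, this holds on all of these
circles. Since $h_0$ is even, condition {\bf (b)} follows.
\end{proof}

\section{Higher dimensions}

To assemble the quadratic forms of different three-dimensional projections, we
need to know that a plane determines its own axis.

\begin{lemma}\label{oneaxis}
Let $p$ and $q$ be odd continuous functions on a circle, neither of them linear.
Suppose that the circle is divided into four arcs, in antipodal pairs, with $p$
vanishing on one pair and $q$ on the other. Then at most one reflection $\sigma$
satisfies \eqref{refl}.
\end{lemma}

\begin{proof}
The product of two such reflections would be a rotation $\rho\neq I$ preserving
the nonzero odd distributions $p''+p$ and $q''+q$. The closed group generated by
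$\rho$ cannot contain $-I$, so $\rho$ has odd order at least $3$. The supports of
both distributions are invariant under $\rho$ and $-I$. Each therefore meets
every open arc longer than $\pi/3$. But one of the four arcs has length at least
$\pi/2$, and its interior misses one of the supports.
\end{proof}

\begin{proof}[{\bf\em Proof of Theorem~\ref{main} for $n>3$}]
Let $E$ be a three-dimensional subspace containing a plane of $\Lambda$. The pair
$(K_E,L_E)$ is exceptional. So there are a quadratic form $Q_E$ and linear
functions $\ell_E,\ell'_E$ on $E$ such that $p-\ell_E$, $q-\ell'_E$ and $h_0$
satisfy {\bf (a)} and {\bf (b)} there.

Let $\xi\in\Lambda$ lie in $E$. Reflection in the upper axis of $Q_E|_\xi$ is a
congruence. By Lemma~\ref{oneaxis}, this axis does not depend on $E$. Neither
does $\ell_E|_\xi$, since it agrees with $p$ near the lower axis. The same is
true of $\ell'_E|_\xi$.

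Two planes of $\Lambda$ with a common nonzero vector lie in a common $E$. So the
functions $\ell_E|_\xi$ define a single function on the union of the planes of
$\Lambda$, and so do the functions $\ell'_E|_\xi$. By Lemma~\ref{poly}, we can
translate $K$ and $L$ so that both functions vanish on a nonempty open set of
planes $\NN\subseteq\Lambda$. Then $\ell_E=\ell'_E=0$ whenever $E$ contains a
plane of $\NN$.

Shrink $\NN$ and choose $\epsilon>0$ so that $|p|$ and $|q|$ each exceed
$\epsilon$ somewhere on the unit circle of every plane of $\NN$. For each $E$ as
above, replace $Q_E$ by $\alpha Q_E+\beta|u|^2$, with $\alpha>0$, so that
\begin{equation}\label{normal}
\inf\{Q_E(u):|p(u)|>\epsilon\}=1,\qquad
\sup\{Q_E(u):|q(u)|>\epsilon\}=-1,
\end{equation}
where $u$ ranges over the unit sphere of $E$. This is possible because the two
numbers lie on opposite sides of the middle eigenvalue of $Q_E$.

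The numbers in \eqref{normal} do not change if $u$ is restricted to a plane
$\xi\in\NN$ in $E$. Indeed, $|p|$ and $|q|$ are functions of $Q_E$, and the
values of $Q_E$ on the unit circle of $\xi$ fill an interval reaching into both
sets. The form $Q_E|_\xi$ is determined by its upper axis and these two
normalizations, so it does not depend on $E$. As before, Lemma~\ref{poly} gives a
quadratic form $Q$ on $\RR^n$ such that, after shrinking $\NN$, we have
$Q_E=Q|_E$ whenever $E$ contains a plane of $\NN$.

Let $u$ be a point of differentiability of $p$ that is not an eigenvector of $Q$,
and let $M=(Qu-Q(u)u)^\perp$. The planes $\xi\in\NN$ not contained in $M$ meet
$M$ in lines, whose union is a nonempty open subset of $M$ apart from the origin.
Take $\tau\in\xi\cap M$, and a three-dimensional $E$ containing $\xi$ and $u$.
Then $u$ is a regular point of $Q_E$ on the sphere, and $\tau-(\tau\cdot u)u$ is
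tangent to its level curve. So the derivative of $p$ vanishes in this direction.
These directions span the tangent space at $u$ of the level set of $Q$. It
follows that $p$ is constant on each component of each regular level set of $Q$,
and the same argument applies to $q$.

Let $\lambda_1\geq\cdots\geq\lambda_n$ be the eigenvalues of $Q$. A regular level
set $\{Q=t\}$ is diffeomorphic to $\SS^{i-1}\times\SS^{n-i-1}$, where $i$ is the
number of eigenvalues exceeding $t$. If $\lambda_{n-1}<t<\lambda_2$, it is
connected, so the odd functions $p$ and $q$ vanish on it. If $t>\lambda_2$ or
$t<\lambda_{n-1}$, it has two components, distinguished by the sign of $u_1$ or
$u_n$, respectively.

Every $u$ lies in one of the subspaces $E$, and the middle eigenvalue of $Q|_E$
lies in $[\lambda_{n-1},\lambda_2]$ by interlacing. So $p(u)=0$ when
$Q(u)\leq\lambda_{n-1}$, and $q(u)=0$ when $Q(u)\geq\lambda_2$. Since $p$ and $q$
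are continuous and nonzero, we obtain $\lambda_1>\lambda_2$,
$\lambda_{n-1}>\lambda_n$, and condition {\bf (a)}.

Finally, let $\xi$ be a plane on which neither $p$ nor $q$ vanishes identically.
Then $\xi\in\Lambda$, and reflection in the upper axis of $Q|_\xi$ satisfies
\eqref{refl}. By Lemma~\ref{oneaxis}, it is the congruence obtained above from
any $E\supseteq\xi$. So it preserves $h_0$, and {\bf (b)} holds.
\end{proof}

\section{Volume and covering}

Although sets with congruent planar shadows can fail to be congruent, they
cannot differ in size.

\begin{corollary}\label{volume}
If $K,L\in\KK_n$ have congruent planar shadows, then they have the same volume.
More generally, for every subspace $\eta$, the sets $K_\eta$ and $L_\eta$ have
the same intrinsic volumes of every order.
\end{corollary}

\begin{proof}
The hypothesis is preserved by projection, and by adding the same ball to both
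sets. By Steiner's formula it therefore suffices to compare volumes. We may
assume that $n\geq3$ and that $(K,L)$ is exceptional.

Mixed volumes and mixed area measures extend multilinearly to differences of
support functions, such as $h_0$, $p$ and $q$. By \eqref{split}, the difference
of the volumes is a linear combination of the mixed volumes
$V(h_0[i],p[j],q[k])$ with $i+j+k=n$ and $k$ odd. If $j$ is even, this term
vanishes, because mixed volumes are invariant under $u\mapsto-u$. If $j$ is odd,
the term equals
$$\frac1n\int_{\SS^{n-1}}p\;dS\bigl(h_0[i],p[j-1],q[k]\bigr).$$
Mixed area measures are locally determined by support functions. So this measure
vanishes on the open set $\{Q>\lambda_{n-1}\}$, where $q=0$. Outside that set,
$p=0$.
\end{proof}

\begin{corollary}\label{unique}
Suppose that $K,L\in\KK_n$, $n\geq3$, have congruent planar shadows.
\begin{enumerate}
\item[\bf (i)] If at most one planar shadow of $K$ is centrally symmetric, then
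$K$ is a translate of $\pm L$.
\item[\bf (ii)] If $h_K$ is real-analytic on $\SS^{n-1}$, then $K$ is a translate
of $\pm L$.
\item[\bf (iii)] If $K$ has constant width, then $K$ and $L$ are congruent.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $(K,L)$ is exceptional. The plane of the first and last coordinate
axes contains two lines on which $Q=\lambda_2|u|^2$. Each spans, with the second
coordinate axis, a plane on which $Q=\lambda_2|u|^2$ identically. The odd part
$p+q$ of $h_K$ vanishes on both planes, so both shadows are centrally symmetric.
This proves {\bf (i)}.

The function $p$ is even in $u_n$, while $q$ is odd in $u_n$. If $p+q$ is
analytic, then so is $q$, and $q$ vanishes on an open set. So $q=0$, a
contradiction. This proves {\bf (ii)}.

If $K$ has constant width, then $h_0$ is constant. The reflection
$u_n\mapsto-u_n$ then interchanges $h_K$ and $h_L$, which proves {\bf (iii)}.
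\end{proof}

We return to covering. Let $W$ denote mean width. The following is the analogue
for rigid motions of the mean width theorem of \cite{Klain}, and the reduction
through Kubota's formula is taken from there.

\begin{corollary}\label{cover}
Let $K,L\in\KK_n$, $n\geq3$. Suppose that, for every plane $\xi$, a rigid motion
of $\xi$ carries $K_\xi$ into $L_\xi$. Then $W(K)\leq W(L)$. Equality holds if
and only if $K$ is a translate of $\pm L$ or $(K,L)$ is an exceptional pair.

In particular, if $W(K)=W(L)$, and $K$ satisfies any one of the three hypotheses
of Corollary~\ref{unique}, then a rigid motion carries $K$ onto $L$.
\end{corollary}

\begin{proof}
For every $\xi$ we have $W(K_\xi)\leq W(L_\xi)$. Since mean width is strictly
monotone, equality holds exactly when the two shadows are congruent. By Kubota's
formula, $W(K)$ is the average of the continuous function $\xi\mapsto W(K_\xi)$,
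and likewise for $L$. Now apply Theorem~\ref{main} and Corollary~\ref{unique}.
\end{proof}

Some additional hypothesis is needed in the last assertion. The non-congruent
exceptional pair constructed after Theorem~\ref{main} has equal mean widths, so
neither body contains a congruent copy of the other.

\section{Concluding remarks}

Our argument uses two features of planar shadows. An orthogonal map of a plane
is described by one angle and a sign, and a translation changes a support
function only in its first Fourier mode. The following questions are not settled
by this method.

\begin{enumerate}
\item[I.] Let $3\leq d\leq n-1$. Which pairs $K,L\in\KK_n$ have congruent
projections on every $d$-dimensional subspace?
\end{enumerate}
Zhang's examples exist for these $d$ as well. Congruence of $d$-dimensional
shadows does not formally imply congruence of corresponding planar shadows, since
the motion may carry a plane to a different plane. So Theorem~\ref{main} does
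not apply directly.

\begin{enumerate}
\item[II.] Which pairs of convex bodies have congruent sections by every plane
through a common interior point?
\end{enumerate}
If the congruences fix that point, polarity reduces the question to
Theorem~\ref{main}. When translations are allowed, they act nonlinearly on radial
functions, and the identity \eqref{basic} has no immediate counterpart.

\begin{enumerate}
\item[III.] If the planar shadows of $K$ and $L$ are nearly congruent, how close
is $(K,L)$ to a pair described in Theorem~\ref{main}?
\end{enumerate}
An explicit estimate would extend Corollary~\ref{cover} to sets whose mean widths
are only approximately equal.

\end{document}
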